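\documentclass[a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm,includefoot]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\renewcommand*{\thehyp}{\Alph{hyp}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=\upshape(\roman*)}

\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\HS}{\mathcal H}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}

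\title[Ultraviolet Divergence of Wilson Loops]{Ultraviolet Divergence of Wilson Loops in\\ Three-Dimensional Lattice Yang--Mills Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We study rectangular Wilson loops in lattice Yang--Mills theory on $\IZ^3$ at large inverse coupling $\beta$, for any compact connected gauge group, such as $SU(2)$ or $SU(3)$.
For an $R\times T$ loop with $R\le T$ and $R\le\beta/\log\beta$, we prove that minus the logarithm of the expectation has the order $T\log(1+R)/\beta$.
This determines which rectangles have almost trivial and which have almost Haar distributed holonomy. It also bounds the string tension by $C\beta^{-2}\log^2\beta$, which is the predicted order up to the logarithms.
For long loops of width $1\ll R\le\beta^{1/4}$, we obtain the exact Coulomb constant.
The proof dresses the static charges with random flux lines, estimates their energy by normal ordering, and iterates the resulting inequality over scales.
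\end{abstract}

\maketitle

\section{Introduction}

Lattice Yang--Mills theory assigns a random element of a compact Lie group to every edge of $\IZ^d$.
It was introduced by Wilson \cite{Wil74} as an ultraviolet regularization of gauge theory, and its basic observables are the traces of holonomies around closed paths, called Wilson loops.
Their expectations encode the force between static quarks, and the problem of the continuum limit is usually formulated in terms of them. Introductions and lists of open problems can be found in \cite{Sei82,Cha19}.

Wilson loops are well understood at strong coupling \cite{OS78}, but the continuum limit takes place at weak coupling.
There, their leading behavior has been computed for finite groups in four dimensions \cite{Cha20,Cao20,FLV22}, and detailed results exist for the Villain model with group $U(1)$, see for example \cite{GM82,GS23}.
These works rest on the discreteness of the group or on abelian duality.
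For groups like $SU(2)$, one knows the ultraviolet stability of the three-dimensional theory \cite{Bal85} and the leading term of the free energy \cite{Cha16}, but much less about Wilson loops.

In three dimensions, the inverse coupling $\beta$ is proportional to the inverse lattice spacing, so that a loop of fixed physical size has a length of order $\beta$.
Perturbation theory predicts that the self-energy of a static charge diverges logarithmically, and hence that Wilson loops require a multiplicative renormalization depending on their perimeter, cf.\ \cite{Pol80,Fro80}.
For this reason, recent approaches to the continuum theory smooth the field before taking holonomies \cite{CC24,CCHS24}.
In the present article, we prove that the divergence occurs for every compact connected gauge group, and we find the scale on which it destroys the Wilson loop.

\medskip
To describe the results, let $G\subset U(N)$ be the gauge group and give each plaquette $p$ the weight $\exp(\beta\Re\tr U_p)$.
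Let $W(R,T)$ be the expectation of the normalized character of a non-trivial irreducible representation $\rho$, evaluated on the holonomy around an $R\times T$ rectangle in infinite volume. We write $C_\rho$ for the quadratic Casimir constant. Precise definitions follow in Section~\ref{subsec:fields}. The main examples are
\begin{enumerate}
\item[{[Ex.\,1]}] $G=SU(N)$ in the defining representation, where $C_\rho=N-1/N$;
\item[{[Ex.\,2]}] $G=U(N)$ in the defining representation, where $C_\rho=N$.
\end{enumerate}
For long and wide rectangles with $R\ll\beta$, the prediction is the two-dimensional Coulomb law
\begin{equation}\label{eq:prediction}
-\log W(R,T)\approx \frac{C_\rho}{2\pi\beta}\,T\log R .
\end{equation}
For $R\gg\beta$ and $G=SU(N)$, one expects an area law $-\log W(R,T)\approx\sigma RT$ in the defining representation, with a string tension $\sigma$ of order $\beta^{-2}$ \cite{KKN98,Tep98}.

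Our main result, Theorem~\ref{thm:main}, implies
\begin{equation}\label{eq:intro}
c\,\frac{T\log(1+R)}{\beta}\le-\log W(R,T)\le C\,\frac{T\log(1+R)}{\beta},
\qquad R\le T,\quad R\le\frac{\beta}{\log\beta}.
\end{equation}
Up to a constant in the last condition, this covers all rectangles for which $W(R,T)$ does not tend to zero.
In particular, the holonomy around a square is close to the identity if its side is much shorter than $\beta/\log\beta$, and it is almost Haar distributed if its side is much longer.
We further obtain $\sigma\le C\beta^{-2}\log^2\beta$.
In Theorem~\ref{thm:coulomb}, we show that the right hand side of \eqref{eq:prediction} is an asymptotic upper bound as long as $R\log R\ll\beta$, and that \eqref{eq:prediction} holds for $R\le\beta^{1/4}$.

The upper bound in \eqref{eq:intro} is the harder one. We obtain it as follows.

We view the long sides of the rectangle as the world lines of two static charges. The short side $S$ is then a state of these charges. Its energy has the order $R/\beta$, because all of the flux runs along one line.
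We dress the charges by passing to the state
\begin{equation}\label{eq:dressed}
F=\mathbf E\,\rho(U_\gamma),
\end{equation}
where $\mathbf E$ is the average over a random path $\gamma$ between them, whose mean current approximates the Coulomb field.
A normal ordering argument bounds the energy of $F$ by a multiple of $\beta^{-1}\mathbf E|\gamma\cap\gamma'|$, with $\gamma'$ an independent copy of $\gamma$.

In contrast to an abelian dressing, $F$ is not unitary, and the bound is of no use if the average \eqref{eq:dressed} is close to zero.
However, the distance between $F$ and $S$ is itself controlled by Wilson loops. If $\gamma$ stays in a narrow strip, only thin rectangles occur.
By the symmetry of the lattice, we can treat the long side of a thin rectangle as time and apply the same argument again.
This yields a recursion between squares of different sizes, which is contracting once the ratio of the sizes is a large constant.

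For the lower bound in \eqref{eq:intro}, we freeze all spatial edges and use that the temporal ones fluctuate like a two-dimensional spin system.

\medskip
We now relate these statements to earlier work.

For general groups, the best bounds known to us are Seiler's inequality $W(R,T)\ge W(1,1)^{RT}$ \cite{Sei78} and the perimeter bound of Simon and Yaffe \cite{SY82}. At weak coupling they give
\[
c\,T/\beta\le-\log W(R,T)\le C\,RT/\beta .
\]
These bounds match only for bounded $R$. They locate the critical side of a square somewhere between $\beta^{1/2}$ and $\beta$, they do not decide whether loops of fixed physical size have a vanishing expectation, and they give $\sigma\le C/\beta$.
If the center of $G$ contains a circle on which $\rho$ is non-trivial, as in [Ex.\,2], a logarithmic lower bound is known for all $R$ \cite{GJ77,Fro79,Cha26}. Those arguments do not apply to $SU(N)$.

Several of our tools have been used before.
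The energy estimate in Section~\ref{subsec:IR} is an infrared bound in the sense of \cite{FSS76}. Borgs and Seiler \cite{BS83} proved such a bound for Polyakov loops, and ours is a version of theirs for overlapping paths.
Attaching a Coulomb field to a charge goes back to Dirac \cite{Dir55}.
Averages of group elements along random paths with small overlap appear in \cite{AMM18,GS22}, where the disorder is independent.
The decomposition into layers of spin systems is due to Durhuus and Fr\"ohlich \cite{DF80}, and within a layer we use an argument of Mermin--Wagner type \cite{Mer67}.
The principal new step is the recursion of Section~\ref{subsec:induction}.

\subsection*{Structure of the Article}
Section~\ref{sec:model} defines the model and contains the statements of Theorems~\ref{thm:main} and~\ref{thm:coulomb}.
In Section~\ref{sec:dressing}, we construct the dressed states and derive upper bounds on the self-energy.
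Section~\ref{sec:lower} provides the lower bounds and concludes the proofs.
Two appendices treat reflection positivity and a polynomial extension of $\rho$.

\section{Model and Results}\label{sec:model}

We first fix the gauge group and the charge of the static sources.
\begin{hyp}
In all that follows,
\begin{enumerate}
\item $G$ is a closed connected subgroup of $U(N)$, with Lie algebra $\mathfrak g$;
\item $\rho$ is a non-trivial irreducible unitary representation of $G$ on a space $\HS_\rho$ of dimension $d_\rho$.
\end{enumerate}
\end{hyp}
We regard $\IC^{N\times N}$ as a real Euclidean space, with $x\cdot y\coloneqq\Re\tr(x^*y)$ and norm $|\cdot|$.
If $(Y_j)$ is an orthonormal basis of $\mathfrak g$, then Schur's lemma gives
\begin{equation}\label{eq:casimir}
-\sum\nolimits_j\rho(Y_j)^2=C_\rho\,\mathrm{Id},
\end{equation}
and $C_\rho>0$ because $G$ is connected.
Positive constants $c$, $C$ and $\beta_0$ depend only on $G\subset U(N)$ and $\rho$, unless a subscript indicates otherwise. They may change from line to line. We write $a\wedge b=\min\{a,b\}$.

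\subsection{Lattice Gauge Fields}\label{subsec:fields}
A configuration assigns an element $U_e\in G$ to every oriented edge $e$, such that reversing $e$ inverts $U_e$.
For a path $\gamma=e_1\cdots e_n$, its holonomy is $U_\gamma\coloneqq U_{e_1}\cdots U_{e_n}$.
On the torus $(\IZ/\Lambda\IZ)^3$, the Wilson measure has the density
\begin{equation}\label{eq:wilson}
Z_\Lambda^{-1}\exp\Big(-\frac\beta2\sum_p|U_p-1|^2\Big)\ \propto\ \exp\Big(\beta\sum_p\Re\tr U_p\Big)
\end{equation}
with respect to the product of Haar measures, where $p$ runs over the unoriented plaquettes.
\begin{hyp}
We assume $\beta\ge1$, and $\IP$ is any measure on configurations on $\IZ^3$ which is a weak limit of the measures \eqref{eq:wilson} along a sequence of even $\Lambda\to\infty$.
\end{hyp}
Such limits exist by compactness. They are Gibbs measures, and they are invariant under gauge transformations and all symmetries of the lattice. None of our constants depend on the choice of the limit.
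Writing $\IE$ for the expectation and $U_{R\times T}$ for the holonomy around an $R\times T$ rectangle in a coordinate plane, we set
\[
W(R,T)\coloneqq d_\rho^{-1}\,\IE\tr\rho(U_{R\times T}),\qquad R,T\in\IN_0 .
\]

\subsection{String States and Reflection Positivity}
We call the third coordinate time, and we call an edge temporal or spatial according to its direction.
For $z\in\IZ^2$ and $t\in\IZ$, let $v_z^t$ be the holonomy along the straight path from $(z,0)$ to $(z,t)$.
The field at time $t$ in the temporal gauge is the configuration on $\IZ^2$ given by
\[
U^t_{(z,z')}\coloneqq v_z^t\,U_{((z,t),(z',t))}\,(v_{z'}^t)^{-1}.
\]
A \emph{string state} of length $R$ is a finite linear combination $F$ of the functions $x\mapsto\rho(x_\gamma)$, where $x$ is a configuration on $\IZ^2$ and $\gamma$ is a path from $(0,0)$ to $(R,0)$. We write $F_t\coloneqq F(U^t)$. The string state belonging to the straight path is denoted by $S$.

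We equip $\End(\HS_\rho)$ with the norm $|A|_\rho^2\coloneqq d_\rho^{-1}\tr A^*A$. For random $A$ and $B$, we set $\langle A,B\rangle\coloneqq d_\rho^{-1}\IE\tr A^*B$ and $\|A\|^2\coloneqq\langle A,A\rangle$.
Multiplication by a random unitary from either side preserves $\|\cdot\|$. By translation invariance, $\langle F_s,F_t\rangle$ only depends on $t-s$. Since $\langle S_0,S_T\rangle=W(R,T)$, we have
\begin{equation}\label{eq:delta}
\delta(R,T)\coloneqq\sqrt{2-2W(R,T)}=\|\rho(U_{R\times T})-\mathrm{Id}\|=\|S_T-S_0\| .
\end{equation}
We abbreviate $\delta(R)\coloneqq\delta(R,R)$.

The next lemma lists the standard consequences of reflection positivity \cite{OS78,Sei78,FILS78} that we need. The proof is recalled in Appendix~\ref{app:RP}.
Given $\eta>0$, a unit cube is called \emph{$\eta$-bad} if one of its faces $p$ satisfies $|U_p-1|>\eta$.
\begin{lem}\label{lem:RP}\leavevmode
\begin{enumerate}
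\item For every string state $F$ and $t\in\IN$, we have $\|F_t-F_0\|^2\le t\,\|F_1-F_0\|^2$.
\item $W(R,T)=W(T,R)\in[0,1]$ is non-increasing in both arguments, and $W(R,T)\ge W(R,T')^{T/T'}$ for $T\ge T'\ge1$.
\item The probability that $n$ given distinct unit cubes are all $\eta$-bad is at most $\varepsilon^n$, where
\[
\varepsilon\coloneqq C\beta^{3\dim G/2}\,\e^{-\beta\eta^2/4}.
\]
\end{enumerate}
\end{lem}
By (ii), the static potential and the string tension exist as monotone limits,
\[
V(R)\coloneqq-\lim_{T\to\infty}\frac{\log W(R,T)}T,\qquad \sigma\coloneqq\lim_{R\to\infty}\frac{V(R)}R .
\]

\subsection{The Logarithmic Perimeter Law}
Our main result is the following two-sided bound.
\begin{thm}\label{thm:main}
For all $\beta\ge\beta_0$ and all integers $1\le R\le T$,
\[
c\,\frac{T\log(1+R\wedge\beta)}\beta\ \le\ -\log W(R,T)\ \le\ C\,\frac{T\log(1+R\wedge\beta)}\beta+C\,\frac{RT\log^2\beta}{\beta^2}.
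\]
In particular, $\sigma\le C\beta^{-2}\log^2\beta$.
\end{thm}
\begin{rem}\label{rem:range}
The function $R/\log(1+R)$ is increasing. Hence, for $R\le K\beta/\log\beta$, the last term is at most $C_K$ times the one before it. This gives \eqref{eq:intro}, and it shows that $V(R)$ has the order $\beta^{-1}\log(1+R)$ in this range.
\end{rem}
As the theorem applies to every $\rho$, it yields a criterion for the limit law of the holonomy.
\begin{cor}\label{cor:holonomy}
Consider a sequence of parameters with $\beta\to\infty$ and $1\le R\le T$, and set $\tau\coloneqq T\log(1+R)/\beta$.
\begin{enumerate}
\item $U_{R\times T}$ converges to the identity in probability if and only if $\tau\to0$.
\item The law of $U_{R\times T}$ converges to the Haar measure if and only if $\tau\to\infty$.
\end{enumerate}
\end{cor}
\begin{rem}
In the continuum scaling, $R/\beta$ and $T/\beta$ converge to positive numbers. Then $W(R,T)$ is at most a negative power of $\beta$, and the holonomy becomes Haar distributed, however small the physical size of the loop may be. Thus, without smoothing or renormalization, the law of the holonomy retains no information on the theory.
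\end{rem}
Theorem~\ref{thm:main} and Corollary~\ref{cor:holonomy} are proved in Section~\ref{subsec:proofs}.

\subsection{The Coulomb Constant}
For long rectangles, our estimates also capture the constant in \eqref{eq:prediction}.
\begin{thm}\label{thm:coulomb}
Consider a sequence of parameters with $\beta\to\infty$, $R\to\infty$, $T/R\to\infty$ and $R\log R/\beta\to0$. Then
\[
(1-o(1))\,\frac{C_\rho}{2\pi\beta}\log\big(R\wedge\beta^{1/4}\big)\ \le\ -\frac{\log W(R,T)}T\ \le\ (1+o(1))\,\frac{C_\rho}{2\pi\beta}\log R .
\]
The same bounds hold for $V(R)$.
\end{thm}
\begin{rem}
Suppose that $R\to\infty$, $R\le\beta^{1/4}$ and $\tau\to\tau_0\in(0,\infty)$. Then $W(R,T)\to\e^{-C_\rho\tau_0/2\pi}$ for every $\rho$. Hence, the law of $U_{R\times T}$ converges to that of Brownian motion on $G$ at time $\tau_0/\pi$.
\end{rem}
\begin{rem}
We point out what is not proved here.
For $R=\beta^a$ with $\frac14<a<1$, the constants in Theorem~\ref{thm:coulomb} differ by the factor $4a$.
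For $R$ and $T$ of order $\beta$, we only obtain $\e^{-C\log^2\beta}\le W(R,T)\le\beta^{-c}$, with constants depending on $R/\beta$ and $T/\beta$, while a power of $\beta$ is expected.
We neither construct a continuum limit nor show that $\sigma>0$.
\end{rem}
The proof of Theorem~\ref{thm:coulomb} is also completed in Section~\ref{subsec:proofs}.

\section{Dressing of Static Charges}\label{sec:dressing}
This section contains the upper bounds on $-\log W$.
Section~\ref{subsec:IR} estimates the energy of an average over paths, Section~\ref{subsec:paths} chooses the paths, and Section~\ref{subsec:induction} carries out the induction over scales.

\subsection{Normal Ordering and an Infrared Bound}\label{subsec:IR}
We fix an orientation of each edge of $\IZ^2$ and regard a configuration as a point $x=(x_e)$ in a product of copies of $\IC^{N\times N}$. Polynomials and derivatives $\partial^\alpha$ refer to real orthonormal coordinates on this ambient space.
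\begin{prop}\label{prop:IR}
Let $f$ be a polynomial in finitely many of the $x_e$, with values in a Euclidean space. Then
\[
\IE|f(U^1)-f(U^0)|^2\le\sup_x\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}|\partial^\alpha f(x)|^2,
\]
where the supremum is taken over $G$-valued configurations.
\end{prop}
\begin{proof}
It suffices to show for real-valued $f$ that
\begin{equation}\label{eq:IR}
\IE\big(f(U^1)-f(U^0)\big)^2\le\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}\,\IE\big[\partial^\alpha f(U^0)\,\partial^\alpha f(U^1)\big].
\end{equation}
Indeed, the claim then follows by summing over coordinates and applying the Cauchy--Schwarz inequality.
Both sides of \eqref{eq:IR} are expectations of continuous local functions, so we may work on a large torus.
By Lemma~\ref{lem:kernel}, the pair $(U^0,U^1)$ has a density $k(x,y)m(x,y)$, where $m$ is a positive semidefinite kernel and
\begin{equation}\label{eq:k}
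k(x,y)\coloneqq\e^{\beta x\cdot y}=\sum_\alpha\frac{\beta^{|\alpha|}}{\alpha!}x^\alpha y^\alpha .
\end{equation}
Consider the differential operator $\mathcal D\coloneqq f(\beta^{-1}\nabla)-f$ on the ambient space. Applying it termwise to \eqref{eq:k}, we see that $\mathcal D_x\mathcal D_yk$ is a locally uniformly convergent sum of kernels of the form $u(x)u(y)$. Therefore,
\begin{equation}\label{eq:positivity}
\iint(\mathcal D_x\mathcal D_yk)(x,y)\,m(x,y)\,\dd x\,\dd y\ge0 .
\end{equation}
We have $\mathcal D_yk=(f(x)-f(y))k$. Moreover, for any polynomial $u$ in $x$,
\[
f(\beta^{-1}\nabla_x)(uk)=k\,f(y+\beta^{-1}\nabla_x)u=k\sum_\alpha\frac{\beta^{-|\alpha|}}{\alpha!}\,\partial^\alpha f(y)\,\partial^\alpha u(x).
\]
This is the normal ordering of a product of annihilation and creation operators between coherent states. Choosing $u(x)=f(x)-f(y)$, we find
\[
\mathcal D_x\mathcal D_yk=k\,\Big(\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}\,\partial^\alpha f(x)\,\partial^\alpha f(y)-\big(f(x)-f(y)\big)^2\Big).
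\]
Thus \eqref{eq:positivity} is the same as \eqref{eq:IR}.
\end{proof}
To apply this to string states, we extend $\rho$ to the ambient space.
Lemma~\ref{lem:extension} provides a polynomial $P:\IC^{N\times N}\to\End(\HS_\rho)$ which equals $\rho$ on $G$ and whose derivatives normal to $G$ vanish there. Let $\kappa$ be the least number such that, on $G$,
\[
\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}(\partial^\alpha P)^*\,\partial^\alpha P\le\kappa
\qquad\text{and}\qquad
\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}\,\partial^\alpha P\,(\partial^\alpha P)^*\le\kappa .
\]
The vectors $xY_j$ form an orthonormal basis of the tangent space at $x\in G$. By \eqref{eq:casimir}, the terms with $|\alpha|=1$ therefore add up to $C_\rho/\beta$ in both sums, and
\begin{equation}\label{eq:kappa}
\kappa\le C_\rho\beta^{-1}+C\beta^{-2}.
\end{equation}
From now on, $\mathbf P$ and $\mathbf E$ refer to a random path which is independent of the gauge field.
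\begin{cor}\label{cor:energy}
Let $\gamma$ be a random path in $\IZ^2$ from $(0,0)$ to $(R,0)$, which has length at most $L$ and uses no edge twice. Set $q(e)\coloneqq\mathbf P(e\in\gamma)$ for unoriented edges $e$. Then $F(x)\coloneqq\mathbf E\,\rho(x_\gamma)$ satisfies
\[
\|F_1-F_0\|^2\le\kappa\,\e^{\kappa L}\sum\nolimits_eq(e)^2 .
\]
\end{cor}
\begin{proof}
Let $f_\gamma(x)$ be the ordered product along $\gamma$ of the factors $P(x_e)$ or $P(x_e)^*$, according to the direction in which $e$ is traversed. Then $f\coloneqq\mathbf Ef_\gamma$ is a polynomial extension of $F$.

For a finite non-empty set $E$ of edges, let $I_E$ be the set of multi-indices which involve precisely the edges in $E$. If $\alpha\in I_E$, then $\partial^\alpha f_\gamma=0$ unless $E\subset\gamma$.
Each factor of $f_\gamma$ depends on a different edge and is unitary on $G$. Applying the definition of $\kappa$ to one factor after the other, we obtain for $G$-valued $x$
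\[
\sum_{\alpha\in I_E}\frac{\beta^{-|\alpha|}}{\alpha!}|\partial^\alpha f_\gamma(x)|_\rho^2\le\kappa^{|E|}\,\mathbf 1_{\{E\subset\gamma\}} .
\]
By Minkowski's inequality, the corresponding sum for $f$ is at most $\kappa^{|E|}\mathbf P(E\subset\gamma)^2$. With an independent copy $\gamma'$ of $\gamma$, Proposition~\ref{prop:IR} thus gives
\[
\|F_1-F_0\|^2\le\sum_{E\ne\emptyset}\kappa^{|E|}\,\mathbf P(E\subset\gamma\cap\gamma')=\mathbf E\big[(1+\kappa)^{|\gamma\cap\gamma'|}-1\big]\le\kappa\,\e^{\kappa L}\,\mathbf E|\gamma\cap\gamma'| .
\]
The last expectation equals $\sum_eq(e)^2$.
\end{proof}
For the straight path, the corollary and Lemma~\ref{lem:RP}\,(i) yield
\begin{equation}\label{eq:area}
\delta(R,T)^2\le CRT/\beta,\qquad R\le\beta .
\end{equation}

\subsection{Construction of the Dressed String}\label{subsec:paths}
We need paths which spread out like the Coulomb field, but which have only boundedly many corners on each scale.
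Let $[\,\cdot\,]$ denote rounding to the nearest integer, with ties rounded towards zero. On vectors it acts componentwise.
\begin{lem}\label{lem:dressing}
Let $\lambda\in(1,2]$, and let $w,R\in\IN$ with $4w\le R$. Then there is a string state $F$ of length $R$ such that
\begin{align}
\|F_1-F_0\|^2&\le\kappa\,\e^{4\kappa R}\Big(\frac{\lambda^4}\pi\log w+C_\lambda\frac Rw\Big),\label{eq:energy}\\
\|F_0-S_0\|&\le2\,\delta(2w,R)+2\sum_{j\ge0}\delta\big([w\lambda^{-j}]\big).\label{eq:distance}
\end{align}
\end{lem}
\begin{proof}
We define a random path and then verify the two bounds.

\smallskip\noindent{\em Step 1: The path.}
Let $\varphi\in[0,2\pi)$, $u\in[0,1)$ and $h\in\{w+1,\ldots,2w\}$ be independent and uniformly distributed, and set
\[
z_j\coloneqq w\lambda^{-j-u}(\cos\varphi,\sin\varphi),\qquad j\in\IN_0 .
\]
Then $[z_j]=0$ for large $j$. Joining each $[z_{j+1}]$ to $[z_j]$, first horizontally and then vertically, we obtain a monotone staircase from the origin to $[z_0]$ inside $[-w,w]^2$.
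From $[z_0]$, we continue vertically to the height $\pm h$, where the sign is that of $\sin\varphi$.
The mirror image of this path in the line $\{R/2\}\times\mathbb R$ starts at $(R,0)$. We join the two upper, respectively lower, endpoints by a horizontal segment.
The result is a path $\gamma$ from $(0,0)$ to $(R,0)$. It uses no edge twice and its length is at most $R+10w\le4R$. Let $F(x)\coloneqq\mathbf E\,\rho(x_\gamma)$.

\smallskip\noindent{\em Step 2: Proof of \eqref{eq:energy}.}
The expected number of the points $z_j$ in a subset of the disc $\{|z|<w\}$ is given by the measure
\begin{equation}\label{eq:intensity}
\frac{\dd z}{2\pi\,|z|^2\log\lambda}.
\end{equation}
Let $e$ be an edge whose midpoint $(a,b)$ has the norm $r\ge2$.
If $e$ is horizontal and lies on the first staircase, then some $z_j$ has its first coordinate between $a/\lambda$ and $a$, and its second coordinate within $\frac12$ of $b$. This rectangle has an area of at most $|a|\log\lambda$, and $|z|\ge(r-1)/\lambda$ on it.
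If $e$ is vertical, then some $z_j$ has its first coordinate within $\frac12$ of $a$, and its second coordinate between $b$ and $\lambda b$. This rectangle has an area of at most $|b|\lambda\log\lambda$, and $|z|\ge r-1$ on it.
By \eqref{eq:intensity}, the probability that $e$ lies on the first staircase is therefore at most
\[
\frac{\lambda^2|a|}{2\pi(r-1)^2}\qquad\text{or}\qquad\frac{\lambda^2|b|}{2\pi(r-1)^2},
\]
respectively. By comparison with an integral, the sum of the squares of these probabilities over the edges of $[-w,w]^2$ is at most $\frac{\lambda^4}{2\pi}\log w+C$. The two staircases lie in disjoint squares. Hence, the probability $q'(e)$ that $e$ lies on one of them satisfies
\[
\sum\nolimits_eq'(e)^2\le\frac{\lambda^4}\pi\log w+C,\qquad\sum\nolimits_eq'(e)\le4w .
\]
Let $q''(e)$ be the probability that $e$ lies on one of the three remaining segments.
The density of $z_0$ is at most $C_\lambda w^{-2}$, so the first coordinate of $[z_0]$ takes each value with probability at most $C_\lambda/w$. The same is true for $h$. Thus $q''\le C_\lambda/w$, while $\sum_eq''(e)\le4R$.
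It follows that $q=q'+q''$ satisfies
\[
\sum\nolimits_eq(e)^2\le\sum\nolimits_eq'(e)^2+\frac{C_\lambda}w\sum\nolimits_e\big(2q'(e)+q''(e)\big)\le\frac{\lambda^4}\pi\log w+C_\lambda\frac Rw .
\]
Now \eqref{eq:energy} follows from Corollary~\ref{cor:energy}.

\smallskip\noindent{\em Step 3: Proof of \eqref{eq:distance}.}
Fix a realization of $\gamma$, and let its $i$-th horizontal segment run from $(a_{i-1},b_i)$ to $(a_i,b_i)$.
Let $\gamma_i$ be the path that goes vertically from $(a_{i-1},0)$ to this segment, follows it, and returns vertically to $(a_i,0)$. Let $s_i$ be the straight path with the same endpoints.
Since backtracking does not change a holonomy, we have $\rho(U^0_\gamma)=\prod_i\rho(U^0_{\gamma_i})$ and $S_0=\prod_i\rho(U^0_{s_i})$.
All factors are unitary, and $\gamma_i$ and $s_i$ together bound a rectangle. Thus \eqref{eq:delta} and the symmetry of the lattice imply
\[
\|\rho(U^0_\gamma)-S_0\|\le\sum\nolimits_i\delta\big(|a_i-a_{i-1}|,|b_i|\big).
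\]
By Lemma~\ref{lem:RP}\,(ii), $\delta$ is symmetric and non-decreasing in both arguments.
The step from $[z_{j+1}]$ to $[z_j]$ and its mirror image therefore contribute at most $\delta([w\lambda^{-j}])$ each. The long segment contributes at most $\delta(2w,2R)\le2\delta(2w,R)$.
Averaging over $\gamma$ finishes the proof.
\end{proof}

\subsection{Induction over Scales}\label{subsec:induction}
For every string state $F$ of length $R$, we have $\|S_T-F_T\|=\|S_0-F_0\|$. The triangle inequality and Lemma~\ref{lem:RP}\,(i) hence give
\begin{equation}\label{eq:triangle}
\delta(R,T)\le2\|F_0-S_0\|+\sqrt T\,\|F_1-F_0\| .
\end{equation}
Inserting the dressed string, we bound Wilson loops in terms of smaller ones. This leads to the central estimate of the article.
\begin{prop}\label{prop:perimeter}
For all $\beta\ge1$ and $1\le R\le T$,
\[
1-W(R,T)\le C\,\frac{T\log(1+R)}\beta .
\]
\end{prop}
\begin{proof}
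For $n\in\IN_0$, we set
\[
a_n\coloneqq\sum_{k=0}^n\delta(2^k),\qquad b_n\coloneqq\sqrt{2^n(n+1)/\beta}.
\]
We apply Lemma~\ref{lem:dressing} with $\lambda=2$ and $w=2^{n-1}$. In view of \eqref{eq:kappa} and \eqref{eq:triangle}, we obtain for $n\ge1$, $2^{n+1}\le R\le\beta$ and all $T\in\IN$
\begin{equation}\label{eq:recursion}
\delta(R,T)\le4a_{n-1}+4\,\delta(2^n,R)+C\sqrt{T\,(n+2^{-n}R)/\beta}.
\end{equation}

We first use this for $R=2^{n+1}$, where $\delta(2^n,R)\le\delta(2^{n+1})$. After shifting the index, we get
\begin{equation}\label{eq:thin}
\delta(2^n,T)\le4a_n+C\sqrt{T(n+1)/\beta},\qquad 2^n\le\beta,\quad T\in\IN .
\end{equation}
The cases $n=0$ and $n=1$ of \eqref{eq:thin} are contained in \eqref{eq:area}. Note that the first term on the right hand side does not depend on $T$.

Next, we use \eqref{eq:recursion} for $R=T=2^{n+j}\le\beta$ with $n,j\ge1$, and we estimate the thin rectangle $\delta(2^n,2^{n+j})$ by \eqref{eq:thin}. This gives
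\[
\delta(2^{n+j})\le20\,a_n+C\,2^jb_n .
\]
Summing over $j=1,\ldots,20$, we find $a_{n+20}\le401\,a_n+Cb_n$. Since $b_{n+20}\ge1024\,b_n$, it follows that
\[
\frac{a_{n+20}}{b_{n+20}}\le\frac12\,\frac{a_n}{b_n}+C,\qquad n\ge1,\quad 2^{n+20}\le\beta .
\]
For $n\le20$ with $2^n\le\beta$, the ratio $a_n/b_n$ is bounded by \eqref{eq:area}. By induction, $a_n\le Cb_n$ whenever $2^n\le\beta$.

If $R\le\beta/2$, we choose $n$ with $R\le2^n<2R$. Then \eqref{eq:thin} and $R\le T$ imply
\[
\delta(R,T)\le\delta(2^n,T)\le C\sqrt{T\log(1+R)/\beta},
\]
which is the claim by \eqref{eq:delta}. If $R>\beta/2$, the claim is trivial for $C$ large.
\end{proof}
Now that the dressed string is known to be close to the straight one, we can let $\lambda$ tend to one.
\begin{prop}\label{prop:sharp}
The upper bound on $-T^{-1}\log W(R,T)$ in Theorem~\ref{thm:coulomb} holds.
\end{prop}
\begin{proof}
Fix $\lambda\in(1,2]$, and let $F$ be the state from Lemma~\ref{lem:dressing} with $w=\lfloor R/4\rfloor$. We insert Proposition~\ref{prop:perimeter} into \eqref{eq:distance} and sum a geometric series. Using \eqref{eq:kappa} and $R/\beta\to0$ in \eqref{eq:energy}, we obtain
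\[
\|F_0-S_0\|^2\le C_\lambda\frac{R\log R}\beta,\qquad\|F_1-F_0\|^2\le(\lambda^4+o(1))\,\frac{C_\rho\log R}{\pi\beta}.
\]
Let $T'\coloneqq T\wedge\lceil(R\beta/\log R)^{1/2}\rceil$, so that $T'/R\to\infty$ and $T'\log R/\beta\to0$. By \eqref{eq:triangle},
\[
1-W(R,T')=\tfrac12\delta(R,T')^2\le(\lambda^4+o(1))\,\frac{C_\rho}{2\pi\beta}\,T'\log R .
\]
The right hand side tends to zero, so the same bound holds for $-\log W(R,T')$. By Lemma~\ref{lem:RP}\,(ii), it carries over from $T'$ to $T$. Since $\lambda>1$ was arbitrary, the statement follows.
\end{proof}

\section{Lower Bounds on the Self-Energy}\label{sec:lower}
We now show that the logarithm is really present.
In Section~\ref{subsec:layer}, we study one layer of temporal edges in an almost flat spatial field.
Section~\ref{subsec:large} combines the layers and controls the exceptional ones, and Section~\ref{subsec:proofs} collects the proofs of the main results.

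\subsection{Fluctuations in One Layer}\label{subsec:layer}
Let $r\in\IN$ and $\ell\coloneqq\log(1+r)$. Let $B\coloneqq[-r,r]^2\cap\IZ^2$, and let $B^\circ\coloneqq(-r,r)^2\cap\IZ^2$.
We fix two configurations $x,y$ on the edges of $B$, as well as elements $g_z\in G$ for $z\in B\setminus B^\circ$.
Let $\mu$ be the probability measure for $(g_z)_{z\in B^\circ}$ whose density is proportional to $\e^{-H}$, where
\[
H\coloneqq-\beta\sum_{e=(z,z')}\Re\tr u_e,\qquad u_e\coloneqq x_e\,g_{z'}\,y_e^{-1}g_z^{-1}.
\]
Here every edge of $B$ is counted once. This is the conditional law of the temporal edges above $B^\circ$ between two consecutive times. We write $\mu(\cdot)$ also for expectations.
\begin{lem}\label{lem:layer}
Let $\eta\in(0,1)$. Assume that $|x_p-1|\le\eta$ for all plaquettes $p$ of $B$, and that $\mu(\max_e|u_e-1|>\eta)\le\eta$. Then
\[
\big\|\mu\big(\rho(g_0)\big)\big\|_\op^2\le\Big(1+\frac{C_\rho}J\Big)^{-1},\qquad J\coloneqq\beta\Big(\frac{2\pi}\ell+\frac C{\ell^2}+Cr^4\eta^2\Big).
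\]
\end{lem}
\begin{proof}
A gauge transformation of $x$ can be compensated by multiplying each $g_z$ from the left by a fixed element. This changes neither the assumptions nor the claim.
We may therefore assume that $x_e=1$ on all vertical edges and on the horizontal axis. Then $|x_e-1|\le r\eta$ for all $e$.

Set $\chi_z\coloneqq\max\{0,1-\log(1+|z|)/\ell\}$. This function vanishes outside $B^\circ$, it satisfies $\chi_0=1$, and
\begin{equation}\label{eq:capacity}
\sum_{e=(z,z')}(\chi_z-\chi_{z'})^2\le\frac{2\pi}\ell+\frac C{\ell^2}.
\end{equation}
For $Y\in\mathfrak g$, let $\partial_Y$ be the derivative at $s=0$ along the flow $g_z\mapsto\e^{s\chi_zY}g_z$. It is linear in $Y$, and the flow preserves the Haar measure. Hence, for smooth functions $\Phi$,
\begin{equation}\label{eq:parts}
\mu(\partial_Y\Phi)=\mu(\Phi\,\partial_YH).
\end{equation}

Let $|Y|=1$ and $e=(z,z')$, and abbreviate $\tilde Y\coloneqq x_eYx_e^{-1}$ and $A\coloneqq\chi_zY-\chi_{z'}\tilde Y$.
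The flow turns $\tr u_e$ into $\tr(\e^{-s\chi_zY}\e^{s\chi_{z'}\tilde Y}u_e)$. As $A^*=-A$ and commutators are traceless, we find
\begin{align*}
-\partial_Y^2\Re\tr u_e&=\Re\tr(A^*A\,u_e)+\chi_z\chi_{z'}\Re\tr\big([Y,\tilde Y](u_e-1)\big)\\
&\le|A|^2+|[Y,\tilde Y]|\,|u_e-1| .
\end{align*}
We have $|Y-\tilde Y|\le2r\eta$. Consequently $|[Y,\tilde Y]|\le4r\eta$ and
\[
|A|^2=(\chi_z-\chi_{z'})^2+\chi_z\chi_{z'}|Y-\tilde Y|^2\le(\chi_z-\chi_{z'})^2+4r^2\eta^2 .
\]
By assumption, $\mu(|u_e-1|)\le C\eta$, and $B$ has at most $Cr^2$ edges. Together with \eqref{eq:capacity} and \eqref{eq:parts}, this proves
\begin{equation}\label{eq:fisher}
\mu\big((\partial_YH)^2\big)=\mu(\partial_Y^2H)\le J\,|Y|^2,\qquad Y\in\mathfrak g .
\end{equation}

Now let $\psi\in\HS_\rho$ be a unit vector, and set $\Phi\coloneqq\rho(g_0)\psi$ and $\phi\coloneqq\mu(\Phi)$. Then $\partial_Y\Phi=\rho(Y)\Phi$, so that \eqref{eq:parts} gives $\rho(Y)\phi=\mu((\Phi-\phi)\,\partial_YH)$.
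By \eqref{eq:fisher}, the map $Y\mapsto\partial_YH$ from $\mathfrak g$ to $L^2(\mu)$ has a norm of at most $\sqrt J$, and so does its adjoint. We apply the adjoint to each real coordinate of $\Phi-\phi$ and use \eqref{eq:casimir}. This yields
\[
C_\rho|\phi|^2=\sum\nolimits_j|\rho(Y_j)\phi|^2\le J\,\mu\big(|\Phi-\phi|^2\big)=J\,(1-|\phi|^2),
\]
which is the statement.
\end{proof}

\subsection{Removal of Large Fields}\label{subsec:large}
The layers which violate the assumptions of Lemma~\ref{lem:layer} are too rare to matter, for any length of the loop.
\begin{prop}\label{prop:lower}
Let $\beta\ge\beta_0$, let $r\in\IN$ with $r\le\beta^{1/4}/\log\beta$, and set $\ell=\log(1+r)$. Then, for $R\ge2r$ and all $T\in\IN$,
\[
-\log W(R,T)\ge\frac{C_\rho T}\beta\,\frac{\ell^2}{2\pi\ell+C}.
\]
For $R=r=1$, the same holds with an additional factor $\frac12$.
\end{prop}
\begin{proof}
We place the two temporal sides of the rectangle above $(0,0)$ and $(R,0)$, between the times $0$ and $T$.
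Let $I$ be the set of all pairs $i=(z,t)$ with $z\in\{(0,0),(R,0)\}$ and $t\in\{0,\ldots,T-1\}$. If $R=1$, we only admit $z=(0,0)$.
To $i\in I$, we associate the box $Q_i\coloneqq(z+[-r,r]^2)\times[t,t+1]$, which consists of $4r^2$ unit cubes, and the set $E_i$ of temporal edges in $Q_i$ above $z+B^\circ$.
Every plaquette containing an edge of $E_i$ lies in $Q_i$. For $j\ne i$, the box $Q_j$ contains no edge of $E_i$ and no cube of $Q_i$.

Let $\mathcal G$ be the $\sigma$-algebra generated by all edges outside $\bigcup_iE_i$. Given $\mathcal G$, the families $(U_e)_{e\in E_i}$ are independent, and each has a law of the form considered in Section~\ref{subsec:layer}.
The rectangle contains exactly one edge $e_i$ from each $E_i$. Setting $M_i\coloneqq\IE[\rho(U_{e_i})\,|\,\mathcal G]$, we thus have
\begin{equation}\label{eq:product}
W(R,T)\le\IE\prod_{i\in I}\|M_i\|_\op .
\end{equation}

We choose $\eta\coloneqq\beta^{-1/2}\log\beta$, so that $r^4\eta^2\le\log^{-2}\beta\le C\ell^{-2}$. Let $A_i$ be the event that $Q_i$ contains an $\eta$-bad cube, and let $\pi_i\coloneqq\IP(A_i\,|\,\mathcal G)$.
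The spatial plaquettes are $\mathcal G$-measurable. Hence, if $\pi_i\le\eta<1$, both assumptions of Lemma~\ref{lem:layer} are satisfied. Otherwise we use $\|M_i\|_\op\le1$. In either case,
\[
\|M_i\|_\op\le\theta+\frac{\pi_i}\eta,\qquad\theta\coloneqq\Big(1+\frac{C_\rho}\beta\,\frac{\ell^2}{2\pi\ell+C}\Big)^{-1/2}.
\]
The events $A_i$ are independent given $\mathcal G$. By Lemma~\ref{lem:RP}\,(iii) and a union bound, every $I'\subset I$ therefore satisfies
\[
\IE\prod_{i\in I'}\pi_i=\IP\Big(\bigcap_{i\in I'}A_i\Big)\le(4r^2\varepsilon)^{|I'|}.
\]
For our choice of $\eta$, the number $\varepsilon$ decays faster than any power of $\beta$. Expanding the product in \eqref{eq:product}, we get for $\beta\ge\beta_0$
\[
W(R,T)\le\big(\theta+4r^2\varepsilon/\eta\big)^{|I|}\le(\theta+\beta^{-2})^{|I|}.
\]
Finally,
\[
-\log(\theta+\beta^{-2})\ge\frac{C_\rho}{2\beta}\,\frac{\ell^2}{2\pi\ell+C}-O\Big(\frac{\log^2\beta}{\beta^2}\Big).
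\]
As $\ell\ge\log2$, the error can be absorbed by doubling $C$. The statement follows, because $|I|=2T$ for $R\ge2$ and $|I|=T$ for $R=1$.
\end{proof}

\subsection{Proofs of the Main Results}\label{subsec:proofs}
It remains to combine the estimates.
\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
We apply Proposition~\ref{prop:lower} with
\begin{equation}\label{eq:r}
r\coloneqq\max\Big\{1,\Big\lfloor\frac R2\wedge\frac{\beta^{1/4}}{\log\beta}\Big\rfloor\Big\}.
\end{equation}
Then $\ell\ge c\log(1+R\wedge\beta)$, which proves the lower bound.

For the upper bound, let $C_0\ge1$ be the constant in Proposition~\ref{prop:perimeter} and set $R_0\coloneqq\lfloor\beta/(2C_0\log\beta)\rfloor$.
First assume $R\le R_0$, and let $T_0\coloneqq\lfloor\beta/(2C_0\log(1+R))\rfloor\ge R_0$.
If $R\le T\le T_0$, then $1-W(R,T)\le\frac12$, and hence
\[
-\log W(R,T)\le2\big(1-W(R,T)\big)\le2C_0\,\frac{T\log(1+R)}\beta .
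\]
By Lemma~\ref{lem:RP}\,(ii), the bound between the outer terms extends from $T=T_0$ to all larger $T$.
If $R_0<R\le T$, the same lemma, applied in the other direction, gives
\[
-\log W(R,T)\le-\frac R{R_0}\log W(R_0,T)\le C\,\frac{RT\log^2\beta}{\beta^2}.
\]
The bound on $\sigma$ follows by letting $T\to\infty$ and then $R\to\infty$.
\end{proof}
\begin{proof}[\textbf{Proof of Corollary~\ref{cor:holonomy}}]
By gauge invariance, the law of $U_{R\times T}$ is invariant under conjugation. By the Peter--Weyl theorem, the two kinds of convergence are thus equivalent to $W(R,T)\to1$ and $W(R,T)\to0$, respectively, for every non-trivial irreducible $\rho$.

If $\tau\le K$, then $R\log(1+R)\le K\beta$ and hence $R\le C_K\beta/\log\beta$. In this case, Remark~\ref{rem:range} gives $c\tau\le-\log W(R,T)\le C_K\tau$ for large $\beta$.
If $\tau\to\infty$, then $-\log W(R,T)\ge c\,(\tau\wedge\log\beta)\to\infty$.
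Both equivalences follow by passing to subsequences.
\end{proof}
\begin{proof}[\textbf{Proof of Theorem~\ref{thm:coulomb}}]
The upper bound is Proposition~\ref{prop:sharp}.
For $r$ as in \eqref{eq:r}, we have $\ell=(1+o(1))\log(R\wedge\beta^{1/4})\to\infty$, so the lower bound follows from Proposition~\ref{prop:lower}.
To treat $V(R)$, we choose $T\ge R^2$ for each member of the sequence so large that $-T^{-1}\log W(R,T)$ is within $\beta^{-2}$ of $V(R)$.
\end{proof}

\appendix
\section{Reflection Positivity}\label{app:RP}
The material of this appendix is well known, see \cite{OS78,Sei82}. We include it in the form in which it is used above. Recall the kernel $k$ from \eqref{eq:k}.
\begin{lem}\label{lem:kernel}
On a torus of even side $\Lambda\ge4$, the pair $(U^0,U^1)$ has a density $k(x,y)m(x,y)$ with respect to the Haar measure, where $m$ is a continuous positive semidefinite kernel.
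\end{lem}
\begin{proof}
By a gauge transformation acting only at the times $1$ and $\Lambda/2$, we set the temporal edges between the times $0$ and $1$, and those between $\Lambda/2$ and $\Lambda/2+1$, to the identity. The fields at the times $0$ and $1$ are then $U^0$ and $U^1$.
The remaining edges form two slabs, which are exchanged by the reflection $t\mapsto1-t$. If we identify the slabs by this reflection, their configurations $\omega$ and $\omega'$ have the joint density
\begin{equation}\label{eq:slabs}
\phi(\omega)\,\phi(\omega')\,k(x,y)\,k(x',y').
\end{equation}
Here $\phi$ is continuous and positive, $x,x'$ are the restrictions of $\omega$ to its two boundary planes, and $y,y'$ are those of $\omega'$.
We integrate out all variables except $x$ and $y$. Since $k(x',y')$ is positive semidefinite by \eqref{eq:k}, the result has the stated form.
\end{proof}
\begin{proof}[\textbf{Proof of Lemma~\ref{lem:RP}}]
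Set $\Gamma(t)\coloneqq\langle F_0,F_t\rangle$, let $\zeta_0,\ldots,\zeta_n\in\IC$, and first work on a large torus.
Given the spatial edges at the times $0$ and $\Lambda/2$, the two halves of the torus are independent and have the same law up to reflection. Therefore,
\[
\sum\nolimits_{s,t}\overline{\zeta_s}\zeta_t\,\Gamma(s+t)=\Big\langle\sum\nolimits_s\zeta_sF_{-s},\sum\nolimits_t\zeta_tF_t\Big\rangle\ge0 .
\]
Similarly, $\sum_{s,t}\overline{\zeta_s}\zeta_t\,\Gamma(s+t+1)\ge0$, because \eqref{eq:slabs} is a positive semidefinite kernel.
Both inequalities pass to the limit $\Lambda\to\infty$. As $\Gamma$ is bounded, Stieltjes' moment theorem gives $\Gamma(t)=\int s^t\,\dd\nu(s)$ for a positive measure $\nu$ on $[0,1]$.

Now (i) follows from $\|F_t-F_0\|^2=2\int(1-s^t)\,\dd\nu(s)$ and $1-s^t\le t(1-s)$.
For $F=S$, the measure $\nu$ has mass one. Thus (ii) follows from Jensen's inequality and the symmetry of the lattice.

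For (iii), we use the chessboard estimate \cite{FILS78} for the reflections in lattice planes considered above. Being $\eta$-bad is an event that only depends on the edges of the cube and is invariant under its reflections. For such events, the estimate states that on the torus
\[
\IP(n\text{ given cubes are $\eta$-bad})\le\IP(\text{all cubes are $\eta$-bad})^{n/\Lambda^3}.
\]
If all cubes are $\eta$-bad, then at least $\Lambda^3/2$ plaquettes satisfy $|U_p-1|>\eta$. By \eqref{eq:wilson}, this has a probability of at most $Z_\Lambda^{-1}\e^{-\beta\eta^2\Lambda^3/4}$.
Restricting all edges to $|U_e-1|\le\beta^{-1/2}$, we find $Z_\Lambda\ge(c\beta^{-\dim G/2})^{3\Lambda^3}$.
This proves (iii) on the torus. The bound passes to the limit, because the events are open.
\end{proof}

\section{Polynomial Extension of a Representation}
The normal derivatives of an extension of $\rho$ enter the constant $\kappa$. The following choice removes them, which is needed for the sharp constant in Theorem~\ref{thm:coulomb}.
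\begin{lem}\label{lem:extension}
There is a polynomial $P:\IC^{N\times N}\to\End(\HS_\rho)$, in the real coordinates, such that at every $x\in G$ we have $P(x)=\rho(x)$ and the derivative of $P$ vanishes on the normal space of $G$.
\end{lem}
\begin{proof}
Let $\Pi$ be the nearest point projection onto $G$, which is smooth on a tubular neighborhood. The function $\tilde\rho\coloneqq\rho\circ\Pi$ has the two required properties. Since left multiplication by $g\in G$ is an isometry, it is also equivariant, i.e., $\tilde\rho(gx)=\rho(g)\tilde\rho(x)$.

By the Weierstrass theorem, $\tilde\rho$ is a limit of polynomials $Q$ in the $C^1$ norm on a smaller closed neighborhood. Replacing $Q(x)$ by $\int_G\rho(g)^{-1}Q(gx)\,\dd g$, we may assume that these polynomials are equivariant.
The pairs $(Q(1),\dd Q(1))$ with $Q$ an equivariant polynomial form a linear subspace of a finite-dimensional space, and hence a closed set.
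Thus some equivariant polynomial $P$ has the same value and derivative at $1$ as $\tilde\rho$. By equivariance, this then holds at every point of $G$.
\end{proof}

\end{document}
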